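\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Asymptotic stability of multi-vortices for the Ginzburg-Landau heat flow in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ginzburg-Landau heat flow in the whole plane, with fixed core size and degree $d\ge2$ at infinity, as $t\to+\infty$. For data of any size, the dissipated energy is $\frac\pi2(d^2-m)\log t$ to leading order, where $m$ is an integer. Along a set of times of density one, the solution resolves into stationary vortices whose squared degrees add up to $m$.

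Our main result is that the case $m=d$ is asymptotically stable. It is an open condition, satisfied by large perturbations of $d$ well separated vortices. The solution then has exactly $d$ zeros for all large times and converges to the degree one vortex around each of them. The zeros, divided by $\sqrt{t/\log t}$, approach the equilibria of a confined logarithmic gas. The proof carries the localised energy method of C\^ote and Ferriere for domain walls over to a problem with long range interactions and no spectral gap.
\end{abstract}

\section{Introduction}

\subsection{The Ginzburg-Landau flow and its vortices}

We identify $\R^2$ with $\C$, use polar coordinates $(r,\theta)$, and write $a\cdot b=\mathrm{Re}(\bar ab)$ and $a\wedge b=\mathrm{Im}(\bar ab)$. The energy density of an order parameter $u:\R^2\to\C$ is
\[ e(u)=\tfrac12|\nabla u|^2+V(u),\qquad V(u)=\tfrac14(1-|u|^2)^2, \]
and its gradient flow is
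\begin{equation}\tag{GL}\label{GL}
\partial_tu=f(u):=\Delta u+(1-|u|^2)u .
\end{equation}
The equation contains no small parameter. We call \emph{vortex} a nonconstant smooth solution of $f(Q)=0$ with $\int V(Q)<\infty$. The only facts about vortices that we take from the literature are the following.

\begin{theorem}\label{th:cited}
\begin{enumerate}
\item \textup{\cite{BMR}} If $f(Q)=0$ and $\int V(Q)<\infty$, then $|Q|\to1$ at infinity and $\int V(Q)=\frac\pi2\deg(Q)^2$, where $\deg Q$ is the winding number on large circles. In particular, $Q$ is a constant of modulus one if $\deg Q=0$.
\item \textup{\cite{HH}} There is a vortex $U=\rho_1(r)e^{i\theta}$ with $\rho_1$ increasing, $\rho_1'(0)>0$, and $1-\rho_1=O(r^{-2})$, $\rho_1'=O(r^{-3})$ at infinity.
\item \textup{\cite{Mir}} Every vortex of degree $1$ has the form $e^{i\alpha}U(\cdot-a)$.
\end{enumerate}
\end{theorem}

Our main objects are the multi-vortices $U_z=\prod_{j=1}^dU(\cdot-z_j)$. Distinct points $z_j$ carrying degrees $d_j$ interact through
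\[ W(z)=-\pi\sum_{i\ne j}d_id_j\log|z_i-z_j|. \]
The phase of $U_z$ has no limit at infinity and varies slowly between the cores. We therefore compare functions locally uniformly and modulo a local phase:
\[ \mathbf d(u,w)=\sup_{a\in\R^2}\ \inf_{\alpha\in\R}\|u-e^{i\alpha}w\|_{C^1(B(a,1))}. \]

\subsection{Functional spaces and Cauchy problem}

Fix an integer $d\ge2$; negative degrees follow by conjugation. We write $\|\cdot\|$ for the $L^2(\R^2)$ norm and $B_L=B(0,L)$. With $v=e^{-id\theta}u$, let
\[ \T_L(u)=\int_{|x|>L}|\nabla v|^2+V(u),\qquad X_d=\{u\in W^{1,\infty}(\R^2,\C):\T_1(u)<\infty\}. \]
We have
\[ e(u)-\frac{d^2}{2r^2}=\frac12|\nabla v|^2+V(u)+\frac d{r^2}\,v\wedge\partial_\theta v-\frac{d^2}{2r^2}(1-|u|^2). \]
By Wirtinger's inequality, $\xi(r):=\int_{\partial B_r}e(u)-\pi d^2/r$ satisfies
\begin{equation}\label{xiup}
|\xi(r)|\le C\int_{\partial B_r}\big(|\nabla v|^2+V(u)\big)+Cr^{-3},\qquad r\ge1.
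\end{equation}
The renormalised energy is therefore well defined on $X_d$:
\begin{equation}\label{Eren}
\E(u)=\lim_{r\to\infty}\Big(\int_{B_r}e(u)-\pi d^2\log r\Big)=\int_{B_L}e(u)-\pi d^2\log L+O\big(\T_L(u)+L^{-2}\big).
\end{equation}
It is not bounded below. The stress tensor $\mathbb S(u)=\nabla u\otimes\nabla u-e(u)I$ satisfies $\Div\mathbb S(u)=f(u)\cdot\nabla u$. For a compactly supported Lipschitz vector field $Y$ we define the force
\begin{equation}\label{force}
\F(u,Y)=-\int f(u)\cdot(Y_1\partial_1u+Y_2\partial_2u)=\int DY:\mathbb S(u).
\end{equation}

\begin{lem}[Cauchy problem]\label{lem:cauchy}
For $u_0\in X_d$, \eqref{GL} has a unique bounded global solution. It is smooth for $t>0$, stays in $X_d$, and is bounded in $W^{1,\infty}$ in terms of $\|u_0\|_{W^{1,\infty}}$. For $t\ge1$, $u$ and each of its derivatives are bounded by absolute constants. Moreover $\partial_tu\in C((0,\infty),L^2)$, and
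\begin{equation}\label{diss}
\frac d{dt}\E(u)=-\|\partial_tu\|^2,\qquad\frac d{dt}\int\chi\,e(u)=-\int\chi|\partial_tu|^2+\F(u,\nabla\chi).
\end{equation}
Here $\chi$ is Lipschitz, and either decays exponentially with its gradient, or is radial and equal to $1$ near infinity; in the latter case the integral is renormalised as in \eqref{Eren}. Two solutions satisfy $\|u(T)-\tilde u(T)\|_{H^1}\le C_T\|u_0-\tilde u_0\|$ for $T\ge2$.
\end{lem}

\begin{proof}
The maximum principle gives $|u|\le\max(1,\|u_0\|_\infty)$ and $|u|^2\le(1-e^{-2t})^{-1}$. The pointwise bounds follow by parabolic regularity.

For $|x|>1$ we have $\nabla u_0=e^{id\theta}\nabla v_0+idu_0\nabla\theta$ and $\nabla\theta\cdot\nabla u_0\in L^2$, so $\Delta u_0\in H^{-1}$. The function $w=u-u_0$ solves $\partial_tw-\Delta w=\Delta u_0+O\big(|1-|u_0|^2|+|w|\big)$ with $w(0)=0$. Duhamel's formula gives $w\in C([0,\infty),H^1)$ and $\partial_tu\in L^2_{loc}([0,\infty),L^2)$. Since $\partial_tu$ solves a heat equation with bounded potential, it is continuous in $L^2$ for $t>0$.

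The identities \eqref{diss} follow from $\partial_te=-|\partial_tu|^2+\Div(\partial_tu\cdot\nabla u)$ by radial truncation, because $\partial_ru\in L^2$. Finally $\|u(t)-\tilde u(t)\|\le e^t\|u_0-\tilde u_0\|$ by monotonicity of $u\mapsto|u|^2u$, and smoothing on $[1,T]$ gives the $H^1$ bound.
\end{proof}

If $\chi>0$ and $|\nabla\chi|\le\chi/\sigma$, then \eqref{diss} and Young's inequality give
\begin{equation}\label{expw}
\frac d{dt}\int\chi\,e(u)\le\frac1{2\sigma^2}\int_{\{\nabla\chi\ne0\}}\chi\,e(u).
\end{equation}

\subsection{Statement of the main results}

The motion law of vortices was derived formally by Neu \cite{Neu} and E \cite{E}. In the limit of vanishing core size it was proved by Lin \cite{Lin}, Jerrard and Soner \cite{JS}, and Sandier and Serfaty \cite{SS}, and made quantitative by Kurzke and Spirn \cite{KS}. Collisions and splittings were treated by Serfaty \cite{Ser} and by Bethuel, Orlandi and Smets \cite{BOS1,BOS2,BOS3}. These last papers are the closest to the present one: they treat general data, and show that the limiting energy is quantised in terms of $\sum d_j^2$. Being statements about a singular limit, they describe rescalings of one solution of \eqref{GL} on windows of time, along subsequences. They do not follow that solution up to $t=+\infty$.

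At fixed core size, Bauman, Chen, Phillips and Sternberg \cite{BCPS} proved annihilation of vortices in degree $0$. Weinstein and Xin \cite{WX} studied the stability of $U$, with nonlinear results for equivariant perturbations. For the magnetic model, where interactions decay exponentially, see \cite{DS,GS,Zhao}.

For $d\ge2$ the formal law predicts that $d$ simple vortices repel forever, at distances of order
\[ \ell(t)=\sqrt{t/\log t}. \]
To our knowledge this had not been proved, and the behaviour of a general solution of degree $d$ was not known. We begin with general solutions.

\begin{theorem}[Arbitrary data]\label{th:1}
For every $u_0\in X_d$ there is an integer $m=m(u_0)$, with $d\le m\le d^2$ and $m\equiv d\pmod 2$, such that
\begin{equation}\label{quant}
\E(u(t))=-\frac\pi2(d^2-m)\log t+O\big((\log\log t)^2\big)\quad\text{as }t\to+\infty.
\end{equation}
The set $\mathcal G=\{t\ge2:t\|\partial_tu(t)\|^2\le(\log t)^{1/4}\}$ has density one. Every sequence $t_n\to\infty$ in $\mathcal G$ has a subsequence for which there are vortices $Q_1,\dots,Q_J$, of degrees $d_j$, and points $z_j^n$, with $|z_i^n-z_j^n|\to\infty$ for $i\ne j$, such that
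\begin{gather}
\mathbf d\Big(u(t_n),\prod_jQ_j(\cdot-z_j^n)\Big)\to0,\qquad\sum_jd_j=d,\qquad\sum_jd_j^2=m,\notag\\
\sum_jd_j^2|z_j^n|^2=\big(4(d^2-m)+o(1)\big)\,\ell(t_n)^2.\label{moment}
\end{gather}
\end{theorem}

The smallest value $m=d$ corresponds to $d$ vortices of degree one. Let $\mathcal C_d$ be the set of $d$-tuples of distinct points such that
\[ b_j=8\sum_{i\ne j}\frac{b_j-b_i}{|b_j-b_i|^2},\qquad1\le j\le d. \]
These are the critical points of $\mathcal H(b)=\frac14\sum_j|b_j|^2-2\sum_{i\ne j}\log|b_i-b_j|$.

\begin{theorem}[Asymptotic stability of multi-vortices]\label{th:2}
\begin{enumerate}
\item For every $M>0$ there exist $\eps_0,L_0>0$ such that $m(u_0)=d$ whenever, for some $L\ge L_0$,
\begin{equation}\label{crit}
\|u_0\|_{W^{1,\infty}}\le M,\qquad\T_L(u_0)\le\eps_0,\qquad\int_{B_L}e(u_0)\le\pi(d+1)\log L.
\end{equation}
Moreover, if $m(u_0)=d$, then $m(\tilde u_0)=d$ for all $\tilde u_0\in X_d$ with $\|\tilde u_0-u_0\|$ small enough.
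\item Assume $m(u_0)=d$. For all large $t$, $u(t)$ has exactly $d$ zeros $z_1(t),\dots,z_d(t)$, which are smooth in $t$. As $t\to+\infty$,
\[ \mathbf d\big(u(t),U_{z(t)}\big)\to0\qquad\text{and}\qquad\dist\Big(\frac{z(t)}{\ell(t)},\mathcal C_d\Big)\to0. \]
All the distances $|z_i(t)-z_j(t)|$, $i\neq j$, are comparable to $\ell(t)$.
\end{enumerate}
\end{theorem}

Condition \eqref{crit} does not ask $u_0$ to be close to any profile inside $B_L$. Some condition is needed, since an equivariant stationary vortex of degree $d$ has $m=d^2$. For $d=2$ the two theorems give a dichotomy. Either $\E(u(t))\ge-C(\log\log t)^2$ for large $t$, or the solution splits into two simple vortices and
\[ |z_1(t)-z_2(t)|\sim4\sqrt{t/\log t}. \]

The results have three limits. When $m>d$, the resolution is proved only along $\mathcal G$. The distance $\mathbf d$ does not control the phase in the energy norm. Finally, $\mathcal C_d$ is invariant under rotations, and we do not claim that $z(t)/\ell(t)$ converges to a single point of it.

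\medskip

The scheme of the proof comes from the work of C\^ote and Ferriere \cite{CF} on two separating domain walls, which builds on \cite{CI}. One decomposes the solution around a superposition of coherent structures. One then multiplies the energy and the dissipation identity by cut-offs, so that both can be evaluated near one structure at a time, and closes a bootstrap. In \cite{CF} a spectral gap and an integrable interaction give the decay. Both are missing here, and two arguments replace them. First, the energy must decrease at a definite rate unless it lies in one of a discrete family of thin bands; this traps it in a single band. Second, the localised energy of a simple vortex takes the same value at two well chosen times on either side of any given time, which leaves nothing to dissipate in between.

We also use several ideas from the vortex literature. The covering of the cores by Pohozaev's identity is from \cite{BBH}. The balance relation for clusters appears in \cite{Ser,BOS2}. Reading the motion law from the energy density goes back to \cite{Lin,JS}, and the symmetrised form of the interaction is as in \cite{Sch}. The last step of the proof is standard for asymptotic pseudo-trajectories \cite{Ben}.

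Section \ref{sec:main} states four intermediate results and deduces both theorems from them. They are proved in Sections \ref{sec:inf} to \ref{sec:dec}.

\subsection{On the assumptions on the initial data}

Condition \eqref{crit} holds in a large neighbourhood of well separated multi-vortices.

\begin{lem}
For every $M$ there exist $c,D_0>0$ with the following property. Let $D\ge D_0$, $|z_j|\le D$, and $|z_i-z_j|\ge D^{1-1/d^2}$ for $i\ne j$. If
\[ \|w\|_{W^{1,\infty}}\le M,\qquad\|w\|_{H^1}\le c\sqrt{\log D},\qquad\|w\|_{H^1(|x|>D)}\le c, \]
then $m(U_z+w)=d$.
\end{lem}

\begin{proof}
Let $L=KD$ with $K\ge2$. The decay of $1-\rho_1$ and $\rho_1'$ gives $\T_L(U_z)\le C(K^{-2}+D^{-2})$ and
\[ \int_{B_L}e(U_z)=W(z)+\pi d^2\log L+O(1)\le\pi\Big(d+1-\frac1d\Big)\log L+C\log K. \]
Adding $w$ changes the square root of each of these two functionals by at most $C(M)$ times the $H^1$ norm of $w$ on the corresponding region. Thus \eqref{crit} holds, with a larger $M$, if we choose $K$ large, then $c$ small, then $D_0$ large.
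\end{proof}

\section{Proof of the stability}\label{sec:main}

\subsection{Preliminary results}

We fix a smooth radial function $0\le\beta\le1$, equal to $1$ on $B_1$ and supported in $B_2$. The absolute constant $\eps_1\in(0,\frac14]$ is chosen in Section \ref{sec:dec}. For large $T$ we put
\[ \Lambda=\log\log T,\qquad R(T)=4\Lambda\sqrt T. \]
The first result says that no vortex lies beyond $R(T)$ up to time $T$.

\begin{prop}[Localisation at infinity]\label{prop:inf}
For every $M$ there exist $\eps_0,L_0,C$ such that the following holds. Assume that $L\ge L_0$ and
\begin{equation}\label{data}
\|u_0\|_{W^{1,\infty}}\le M,\qquad\T_L(u_0)\le\eps_0,\qquad\int_{B_L}e(u_0)\le M\log L.
\end{equation}
Then for $T\ge L^2$, $0\le t\le T$ and $R=R(T)$, the function $u=u(t)$ satisfies
\begin{equation}\label{conf}
\big|1-|u|^2\big|<\eps_1\ \text{ for }|x|\ge R,\qquad\T_R(u)\le1,\qquad\int_{B_R}e(u)\le C\log R.
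\end{equation}
More precisely, $\T_R(u(t))\le C\big(\T_L(u_0)+1/\log\log L\big)$.
\end{prop}

Every $u_0\in X_d$ satisfies \eqref{data} for some $M$ and all large $L$. Note that \eqref{conf} implies that each disc of radius $4R$ carries energy $O(\log R)$.

The next two results are static. Let $\varrho\ge0$ be a smooth radial function of integral $1$ supported in $B_1$. Given points $z_j$ and degrees $d_j$, set
\[ A_j=\nabla^\perp(\log|\cdot|*\varrho)(\cdot-z_j),\qquad A=\sum_jd_jA_j,\qquad\Omega(b)=\{x:\min_j|x-z_j|>b\}. \]
Thus $\Div A=0$, and $A_j=\nabla\arg(x-z_j)$ outside $B(z_j,1)$. For sequences indexed by $n$, we write $o_b(1)$ for a quantity whose absolute value has $\lim_{b\to\infty}\limsup_{n\to\infty}$ equal to $0$. We usually omit the index $n$.

\begin{lem}[Decomposition]\label{lem:dec}
Let $R=R_n\to\infty$. Let $u=u_n\in X_d$ be bounded in $C^3(\R^2)$, satisfy \eqref{conf} with a fixed $C$, and satisfy $\delta:=\|f(u)\|\le R^{-1/2}$. After extraction, there are vortices $Q_1,\dots,Q_J$, of degrees $d_j\ne0$ with $\sum d_j=d$, and points $z_j=z_j^n\in B_R$ whose mutual distances tend to infinity, with the following properties.
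\begin{enumerate}
\item $u(z_j+\cdot)\to Q_j$ in $C^2_{loc}$, and $\mathbf d\big(u,\prod_jQ_j(\cdot-z_j)\big)\to0$.
\item There is a real function $\psi$ such that $P:=\|\nabla\psi\|\le C\min(\sqrt{\log R},1+R\delta)$ and
\begin{equation}\label{coer}
\int\Big|e(u)-\frac12|A+\nabla\psi|^2\Big|\le C,\qquad\E(u)=W(z)+\frac12P^2+O(1).
\end{equation}
\item If $D=D_n$ is a disc of radius $r=r_n$ with $r(1+P)\delta\to0$, then
\begin{equation}\label{star}
\int_{D\cap\Omega(b)}|\nabla u\otimes\nabla u-A\otimes A|+V(u)=o_b(1).
\end{equation}
\end{enumerate}
\end{lem}

For a vector field $Y$, let
\[ K_Y(z)=\sum_{i\ne j}d_id_j\frac{(Y(z_i)-Y(z_j))\cdot(z_i-z_j)}{|z_i-z_j|^2}. \]

\begin{prop}[Localised energies]\label{prop:loc}
In the setting of Lemma \ref{lem:dec}, put $\mu=\sum d_j^2$ and $\lambda=\log\log R+\log(1+R\delta)$.
\begin{enumerate}
\item If $Y=Y_n$ is supported in a disc of radius $r$, with $|DY|\le C$ and $r(1+P)\delta\to0$, then
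\begin{equation}\label{FK}
\F(u,Y)=\pi K_Y(z)+o(1).
\end{equation}
\item The total energy satisfies
\begin{equation}\label{Etot}
\E(u)=-\pi(d^2-\mu)\log R+\tfrac12P^2+O(\lambda).
\end{equation}
\item If $\chi$ is supported in $B_{2R}$, with $|\chi|\le1$ and $|\nabla\chi|\le(\log R)/R$, then
\begin{equation}\label{Eloc}
\int\chi\,e(u)=\pi\log R\sum_jd_j^2\chi(z_j)+O\big(\lambda+(1+P)\sqrt{\log R}\big).
\end{equation}
\end{enumerate}
\end{prop}

The constants in these two statements do not depend on $n$. Since the statements apply to a subsequence of every sequence, the estimates that we draw from them hold uniformly, by the usual argument by contradiction. Observe that $\mu\ge d$ and $\mu\equiv d\pmod2$, and that $\mu=d$ forces $d_j=1$ for all $j$.

The last result removes the exceptional times when $m=d$.

\begin{prop}[Persistence of simple vortices]\label{prop:all}
Assume \eqref{quant} with $m=d$. For large $t$, $u(t)$ has exactly $d$ zeros $z_j(t)$, smooth in $t$, and $\mathbf d(u(t),U_{z(t)})\to0$. The discs with centres $z_j(t)$ and radius $\sqrt t\,e^{-\frac14\sqrt{\log t}}$ are disjoint, and each carries energy at least $\frac\pi2\log t-C\sqrt{\log t}$.
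\end{prop}

\subsection{Proof of Theorem \ref{th:1}, assuming the preliminary results}

\emph{Step 1. Main bootstrap.}

Assume \eqref{data}. In this step, put $\tau=t+L^2$ and $\Lambda=\log\log\tau$, and let
\[ F(t)=\E(u(t))+\frac\pi2d^2\log\tau,\qquad\text{so that}\qquad F'=\frac{\pi d^2}{2\tau}-\|\partial_tu\|^2. \]
Suppose that $t\ge1$ and $\tau\|\partial_tu(t)\|^2\le\pi d^2$. With $R=R(\tau)$ we have $R\delta\le C\Lambda$, hence $P\le C\Lambda$ and $\lambda\le C\Lambda$. By \eqref{Etot}, there are $C_0$ and $L_0$, depending only on $d$ and $M$, such that for $L\ge L_0$ the value $F(t)$ lies in one of the bands
\[ I_k(t)=\frac\pi2k\log\tau+[-C_0\Lambda^2,C_0\Lambda^2],\qquad k\ge d,\quad k\equiv d\pmod2. \]
For $L_0$ large the bands are disjoint, and their endpoints increase with $t$.

Whenever $t\ge1$ and $F(t)$ lies in no band, we thus have $F'\le-\pi d^2/(2\tau)$. Consequently $F$ cannot leave a band upwards. If it leaves a band downwards, it keeps decreasing until it meets the next one. It cannot remain below $I_d$, because $F\ge-C\log\Lambda$ by \eqref{Eren} and \eqref{conf}. So there is an $m$ such that $F(t)\in I_m(t)$ for all large $t$. This is \eqref{quant}, and $m\le d^2$ because $\E$ is nonincreasing. We also note that
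\begin{equation}\label{below}
m=d\quad\text{if }F(1)\text{ lies below }I_{d+2}(1).
\end{equation}

\medskip
\emph{Step 2. Regular times.}

From now on $T\to\infty$, $\Lambda=\log\log T$, $R=R(T)$, $\ell=\ell(T)$ and $T_0=T/\log^2T$. By \eqref{quant}, for $t\in[T_0,2T]$,
\begin{equation}\label{drop}
\E(u(t))=-\pi(d^2-m)\log R+O(\Lambda^2),\qquad\text{and}\qquad\int_{T_0}^{2T}\|\partial_tu\|^2\le C\Lambda^2.
\end{equation}
Call $t\in[T_0,T]$ \emph{regular} if $T\|\partial_tu(t)\|^2\le(\log T)^{1/4}$. The set $\mathcal B$ of the other times in $[T_0,T]$ satisfies
\begin{equation}\label{badtimes}
|\mathcal B|\le C\Lambda^2T(\log T)^{-1/4},\qquad\int_{\mathcal B}\|\partial_tu\|\,dt\le C\Lambda^2\sqrt T(\log T)^{-1/8}.
\end{equation}
Regular times belong to $\mathcal G$, so $\mathcal G$ has density one. If $T\in\mathcal G$, then $T$ itself is regular.

Lemma \ref{lem:dec} applies at regular times, with $P\le C\Lambda(\log T)^{1/8}$ and $\lambda\le C\Lambda$. Comparing \eqref{Etot} with \eqref{drop} gives first $\mu=m$, and then $P\le C\Lambda$. This proves all of the theorem except \eqref{moment}. It also turns \eqref{Eloc} into
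\begin{equation}\label{Eloc2}
\int\chi\,e(u(t))=\frac\pi2\log T\sum_jd_j^2\chi(z_j)+O\big(\Lambda\sqrt{\log T}\big),
\end{equation}
for $\chi$ supported in $B_{2R}$ with $|\chi|\le C$ and $|\nabla\chi|\le C/\ell$.

\medskip
\emph{Step 3. The vortices lie in $B_{\Lambda^2\ell}$.}

Let $0\le\chi\le1$ be equal to $1$ for $\Lambda^2\ell\le|x|\le R$ and supported in $\frac12\Lambda^2\ell\le|x|\le2R$, with $|\nabla\chi|\le C/(\Lambda^2\ell)$. By \eqref{xiup} and Proposition \ref{prop:inf} at time $T_0$,
\begin{equation}\label{T0}
\int_{B_{2R}\setminus B_{R(T_0)}}e(u(T_0))\le C\Lambda,\qquad R(T_0)\le\frac{4\Lambda\sqrt T}{\log T}\ll\ell.
\end{equation}
By \eqref{diss} and \eqref{drop}, for $t\in[T_0,T]$,
\[ \int\chi\,e(u(t))\le C\Lambda+\frac{C\sqrt{\log T}}{\Lambda^2\ell}\int_{T_0}^T\|\partial_tu\|\le C\frac{\log T}{\Lambda}. \]
Hence $|z_j|<\Lambda^2\ell$ for all $j$, at every time at which \eqref{Eloc2} holds.

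\medskip
\emph{Step 4. Localised dissipation and the second moment.}

Let $\chi$ be supported in $B_{2\Lambda^2\ell}$ with $|D^2\chi|\le C$. Then $|\nabla\chi|\le C\Lambda^2\ell$ and $|\chi|\le C\Lambda^4\ell^2$. By \eqref{drop} and \eqref{badtimes},
\[ \int_{T_0}^T\!\!\int|\chi||\partial_tu|^2\le C\Lambda^6\ell^2=o(T),\qquad\int_{\mathcal B}|\F(u,\nabla\chi)|\,dt\le C\Lambda^4T(\log T)^{-1/8}=o(T). \]
At regular times $\Lambda^2\ell(1+P)\delta\le C\Lambda^3(\log T)^{-3/8}$, so \eqref{FK} applies. Uniformly for $T_0\le t_1\le t_2\le T$, we obtain
\begin{equation}\label{weak}
\Big[\int\chi\,e(u)\Big]_{t_1}^{t_2}=\int_{[t_1,t_2]\setminus\mathcal B}\F(u,\nabla\chi)\,dt+o(T),\qquad\F(u,\nabla\chi)=\pi K_{\nabla\chi}(z)+o(1)\ \text{ off }\mathcal B.
\end{equation}
Take $\chi=|x|^2\beta(x/(\Lambda^2\ell))$. By Step 3, $K_{\nabla\chi}(z)=2(d^2-m)$ at regular times. By \eqref{T0},
\[ \int\chi\,e(u(T_0))\le CR(T_0)^2\log T+C\Lambda^5\ell^2=o(T). \]
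Therefore $\int\chi\,e(u(T))=2\pi(d^2-m)T+o(T)$. If \eqref{Eloc2} holds at time $T$, we apply it to $\chi/(\Lambda^4\ell^2)$ and find that the same integral equals $\frac\pi2\log T\sum d_j^2|z_j|^2+o(T)$. This gives \eqref{moment}.\qed

\subsection{Proof of Theorem \ref{th:2}, assuming the preliminary results}

\emph{Step 1. Data for which $m=d$.}

We may assume $M\ge\pi(d+1)$. Under \eqref{crit}, the monotonicity of $\E$ and \eqref{Eren} give $F(1)\le\frac\pi2(d+1)\log L^2+C$. This lies below $I_{d+2}(1)$ for $L$ large, so $m=d$ by \eqref{below}.

Now let $m(u_0)=d$. Proposition \ref{prop:inf} with $L=\sqrt T$ gives $\T_{R(T)}(u(T))\to0$. By \eqref{quant}, $\int_{B_{R(T)}}e(u(T))=(\pi d+o(1))\log R(T)$. So for one large $T$, the function $u(T)$ satisfies the last two conditions of \eqref{crit} strictly, with $L=R(T)$, and the first with an absolute $M$. By Lemma \ref{lem:cauchy}, the same is true of $\tilde u(T)$ when $\|\tilde u_0-u_0\|$ is small. Hence $m(\tilde u_0)=d$.

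\medskip
\emph{Step 2. The limiting motion.}

Assume $m=d$, and let $z_j(t)$ be the zeros given by Proposition \ref{prop:all}. For $t\in[T_0,T]$, the energy of $u(t)$ in $B_{2R}$ is $\frac\pi2d\log T+O(\Lambda^2)$. The $d$ discs of that proposition contain all of it up to $O(\sqrt{\log T})$. Hence \eqref{Eloc2} holds at \emph{all} times in $[T_0,T]$, and so
\begin{equation}\label{mom2}
\sum_j|z_j(t)|^2\sim4d(d-1)\,\ell(t)^2\qquad\text{as }t\to\infty.
\end{equation}
At regular times, the points of Lemma \ref{lem:dec} are at bounded distance from the zeros. We may therefore use the zeros in \eqref{weak}.

Let $T_n\to\infty$ and $\zeta^n(s)=z(sT_n)/\ell(T_n)$. For $\chi\in C_c^\infty(\R^2)$, apply \eqref{weak} and \eqref{Eloc2} to $\ell^2\chi(\cdot/\ell)$. Since $K_{\nabla\chi}$ is bounded and $|\mathcal B|=o(T)$,
\begin{equation}\label{weak2}
\Big[\sum_j\chi(\zeta_j^n)\Big]_{s_1}^{s_2}=2\int_{s_1}^{s_2}K_{\nabla\chi}(\zeta^n(s))\,ds+o(1),
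\end{equation}
uniformly for $s_1,s_2$ in compact subsets of $(0,1]$. The points $\zeta_j^n$ are bounded by \eqref{mom2}. Taking for $\chi$ the truncated real and imaginary parts of complex powers, we see that the sums $\sum_j(\zeta_j^n)^k$, $1\le k\le d$, are equi-Lipschitz up to $o(1)$. After extraction, the unordered configuration $\zeta^n$ converges locally uniformly on $(0,1]$ to a continuous curve $\zeta$.

This curve has no collision. Suppose that exactly $k\ge2$ points of $\zeta(s_0)$ sit at $a$. Choose $\chi\ge0$ equal to $|x-a|^2$ near $a$, and vanishing near the other points of $\zeta(s_0)$. For $s$ close to $s_0$ and $n$ large, $K_{\nabla\chi}(\zeta^n(s))\ge2k(k-1)-1>0$. By \eqref{weak2}, $\sum_j\chi(\zeta_j(s))<\sum_j\chi(\zeta_j(s_0))=0$ for $s$ slightly smaller than $s_0$, which is absurd.

Taking $\chi$ affine near one point and zero near the others, we now get
\[ \dot\zeta_j=4\sum_{i\ne j}\frac{\zeta_j-\zeta_i}{|\zeta_j-\zeta_i|^2}. \]
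Equivalently, $b(\vartheta)=e^{-\vartheta/2}\zeta(e^\vartheta)$ solves $\dot b=-\nabla\mathcal H(b)$ on $(-\infty,0]$.

\medskip
\emph{Step 3. Convergence of the configuration.}

Let $a(t)=z(t)/\ell(t)$. By Step 2, every sequence $T_n\to\infty$ has a subsequence along which $a(e^\vartheta T_n)$ converges, uniformly for $\vartheta\in[-1,0]$, to a collision-free trajectory $b$ of $-\nabla\mathcal H$. In particular the mutual distances are comparable to $\ell(t)$, and $h(t)=\mathcal H(a(t))$ is bounded.

Suppose that $h$ has no limit. By Sard's theorem, there are a regular value $c$ of $\mathcal H$ and a number $c'$ with $\liminf h<c<c'<\limsup h$. There are then times $t_n<t_n'$, tending to infinity, such that $h(t_n)=c$, $h(t_n')=c'$, and $h\ge c$ on $[t_n,t_n']$. Take $T_n=et_n$. The limit trajectory has $\mathcal H(b(-1))=c$, so $\mathcal H(b(\vartheta))<c$ for $\vartheta>-1$. For large $n$ it follows that $h<c'$ on $[t_n,T_n]$ and that $h(T_n)<c$. The first fact gives $t_n'>T_n$, and the second then contradicts the choice of $t_n'$.

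Thus $h$ converges, and $\mathcal H$ is constant along every limit trajectory. Every limit point of $a(t)$ therefore belongs to $\mathcal C_d$.\qed

\section{Localisation at infinity}\label{sec:inf}

In this section we prove Proposition \ref{prop:inf}. We need a converse of \eqref{xiup}, which we state for any degree.

\begin{lem}[Coercivity on circles]\label{lem:circle}
For each integer $d\ge1$ there exist $b_d,c,C>0$ such that the following holds. If $r\ge b_d$, and $u$ has modulus at least $\frac12$ and degree $d$ on $\partial B_r$, then
\[ \xi(r)\ge c\int_{\partial B_r}\big(|\nabla v|^2+V(u)\big)-Cr^{-3}. \]
\end{lem}

\begin{proof}
Write $v=\rho e^{i\varphi}$ near the circle, with $\varphi$ single valued, and put $\eta=1-\rho^2$. Then
\[ e(u)-\frac{d^2}{2r^2}=\frac12|\nabla v|^2+V(u)+\frac d{r^2}\partial_\theta\varphi-\frac d{r^2}\eta\,\partial_\theta\varphi-\frac{d^2\eta}{2r^2}. \]
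The third term on the right has mean zero. The fourth is bounded by $\frac14|\nabla v|^2+Cr^{-2}V(u)$, and the fifth by $\frac14V(u)+Cr^{-4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inf}]
Let $\chi=\min(1,e^{(r-R)/\sqrt T})$ and
\[ Z(t)=\int_{B_R}\chi\,e(u(t))+\int_R^\infty\xi(t,r)\,dr. \]
Recall that $R/\sqrt T=4\log\log T$ and $L\le\sqrt T$. By \eqref{xiup} and \eqref{data},
\[ Z(0)\le\frac{CM\log L}{\log^4T}+\pi d^2\int_L^R\chi\frac{dr}r+C\big(\T_L(u_0)+L^{-2}\big). \]
The integral is at most $C/\log T$ on $[L,R/2]$, and at most $C/\Lambda$ on $[R/2,R]$. So $Z(0)\le C\kappa$, where $\kappa=\T_L(u_0)+1/\log\log L$.

Since $u$ is uniformly Lipschitz in $x$, there is $\kappa_0(M)\in(0,1]$ such that $\T_R(u)\le\kappa_0$ implies $|1-|u|^2|<\eps_1$ for $|x|\ge R$. For $\eps_0\le\kappa_0$, this applies at $t=0$.

Consider the maximal interval $[0,t^*]\subset[0,T]$ on which $|u|\ge\frac12$ for $|x|\ge R$. On this interval, $u$ has degree $d$ on all circles of radius $r\ge R$, because $\nabla v$ is square integrable there. Lemma \ref{lem:circle} gives
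\[ Z+CR^{-2}\ge\int_{B_R}\chi\,e(u)+c\,\T_R(u). \]
By \eqref{expw}, $Z'\le(Z+CR^{-2})/(2T)$. Hence $\T_R(u(t))\le C\kappa$ on $[0,t^*]$. For $\eps_0$ small and $L_0$ large we have $C\kappa\le\kappa_0$, so $t^*=T$ by continuity.

Finally, \eqref{Eren} and the monotonicity of $\E$ give
\[ \int_{B_R}e(u(t))\le M\log L+\pi d^2\log(R/L)+C\le C\log R.\qedhere \]
\end{proof}

\section{Localised energies}

In this section we prove Proposition \ref{prop:loc}, using Lemma \ref{lem:dec}. We write $z_{ij}=z_i-z_j$.

\subsection{The force}

Fix $b\ge1$ and freeze $Y$ near the cores:
\[ \tilde Y=Y-\sum_j\beta\Big(\frac{x-z_j}b\Big)\big(Y-Y(z_j)\big). \]
For $n$ large, $\tilde Y=Y(z_j)$ on $B(z_j,b)$, and $|D\tilde Y|\le C$ uniformly in $b$. The field $\tilde Y$ is supported in a disc of radius $r+4b$. The first expression in \eqref{force} gives $|\F(u,Y-\tilde Y)|\le Cb^2\delta\to0$. The second, together with \eqref{star}, gives
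\[ \F(u,\tilde Y)=\int D\tilde Y:\big(A\otimes A-\tfrac12|A|^2I\big)+o_b(1). \]
The divergence of the tensor on the right is $(\curl A)A^\perp$. Here $\curl A=2\pi\sum_id_i\varrho(\cdot-z_i)$ and $A_j^\perp=-\nabla(\log|\cdot|*\varrho)(\cdot-z_j)$. We integrate by parts. The terms $i=j$ vanish by symmetry, and the mean value property evaluates the others. The integral equals
\[ 2\pi\sum_{i\ne j}d_id_j\,Y(z_i)\cdot\frac{z_{ij}}{|z_{ij}|^2}=\pi K_Y(z). \]
Letting $n\to\infty$ and then $b\to\infty$ proves \eqref{FK}.

\subsection{Balance of clusters}

Let $r_*=Re^{-\lambda}=R/((1+R\delta)\log R)$, and let $N\ge4$ be a large constant. Call $r\in[1,r_*]$ \emph{separating} if no distance $|z_{ij}|$ lies in $[r/N,Nr]$. The other values of $r$ form a set of bounded measure for $dr/r$. For separating $r$, the relation $|z_{ij}|<r$ is an equivalence relation.

Let $\mathcal I$ be one of its classes, let $k\in\mathcal I$, and set $Y=(x-z_k)\beta((x-z_k)/r)$. Then
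\[ K_Y(z)=\sum_{i\ne j\in\mathcal I}d_id_j+O(N^{-2}),\qquad|\F(u,Y)|\le Cr_*\delta\sqrt{\log R}\to0. \]
Since $P\le C\sqrt{\log R}$, formula \eqref{FK} applies. The sum is an integer, so for $N$ and $n$ large
\[ \sum_{i\ne j\in\mathcal I}d_id_j=0. \]
Let $|\chi|\le1$ and $|\nabla\chi|\le1/r_*$. For separating $r$ we deduce that
\[ \sum_{i,j:\,|z_{ij}|<r}d_id_j\chi(z_i)=\sum_jd_j^2\chi(z_j)+O(r/r_*), \]
where the sum on the left includes $i=j$. Put $\mathcal L_{ij}=\log_+\big(r_*/\max(1,|z_{ij}|)\big)$. Integrating against $dr/r$ on $[1,r_*]$ gives
\begin{equation}\label{bal}
\sum_{i,j}d_id_j\chi(z_i)\mathcal L_{ij}=\log r_*\sum_jd_j^2\chi(z_j)+O(1).
\end{equation}

\subsection{Expansion of the energies}

Since $|z_{ij}|\le2R$,
\[ W(z)+\pi d^2\log R=\pi\sum_{i,j}d_id_j\log\frac R{\max(1,|z_{ij}|)}=\pi\sum_{i,j}d_id_j\mathcal L_{ij}+O(\lambda). \]
Together with \eqref{coer}, and \eqref{bal} for $\chi=1$, this gives \eqref{Etot}.

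Now let $\chi$ be as in \eqref{Eloc}, so that $|\nabla\chi|\le1/r_*$. We have $\|A\|_{L^2(B_{2R})}+P\le C\sqrt{\log R}$. Hence, by \eqref{coer},
\[ \int\chi\,e(u)=\frac12\sum_{i,j}d_id_j\int\chi\,A_i\cdot A_j+O\big((1+P)\sqrt{\log R}\big). \]
In each integral, the region outside $B(z_i,r_*)$ contributes $O(\lambda)$. Inside that disc, replacing $\chi$ by $\chi(z_i)$ costs $O(1)$, because $|x-z_i||A_i|\le C$ and $\int_{B(z_i,r_*)}|A_j|\le Cr_*$. Integrating on circles centred at $z_i$, and using the circulation of $A_j$, gives
\[ \int_{B(z_i,r_*)}A_i\cdot A_j=2\pi\mathcal L_{ij}+O(1). \]
Thus \eqref{Eloc} follows from \eqref{bal}.\qed

\section{Evolution of the energy near a vortex}

In this section we prove Proposition \ref{prop:all}. Let $T\to\infty$ along any sequence. It suffices to obtain the conclusions at time $T$ along a subsequence. Here $R=R(2T)$. We may use \eqref{drop}, which is a consequence of \eqref{quant} alone.

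\subsection{Two slow times}

The interval $[Te^{-2\sqrt{\log T}},Te^{-\sqrt{\log T}}]$ has measure $\sqrt{\log T}$ for $ds/s$. By \eqref{drop}, it contains a number $\sigma^2$ such that the times $T_\pm=T\pm\sigma^2$ satisfy
\begin{equation}\label{slow}
\sigma\|\partial_tu(T_\pm)\|\le C\Lambda(\log T)^{-1/4}.
\end{equation}
Lemma \ref{lem:dec} applies at both times, with $\lambda\le C\sqrt{\log T}$. By \eqref{Etot} and \eqref{drop} we have $\mu\le d$, so there are exactly $d$ vortices, all of degree one. Then \eqref{coer} and \eqref{drop} give
\[ \pi\sum_{i\ne j}\log\frac{2R}{|z_i-z_j|}+\frac12P^2\le C\Lambda^2, \]
and every term on the left is nonnegative. Hence, at $T_\pm$,
\[ P\le C\Lambda,\qquad|z_i-z_j|\ge Re^{-C\Lambda^2}\quad(i\neq j). \]
Put $r=\Lambda^4\sigma$. Then $r$ is negligible compared to the mutual distances. By \eqref{slow}, $r(1+P)\delta\le C\Lambda^6(\log T)^{-1/4}\to0$. So \eqref{star} holds at $T_\pm$ on all discs of radius $3r$. We denote by $a_1,\dots,a_d$ the points $z_j$ at time $T_-$.

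\subsection{Away from the vortices}

Let $S$ be a set of diameter at most $R$. Apply \eqref{expw} with $\chi=\exp(-\dist(x,S)/\sigma)$. For $t\in[T_-,T_+]$ we obtain
\begin{equation}\label{prop}
\int_Se(u(t))\le3\int_{S+B_{\Lambda^2\sigma}}e(u(T_-))+o(1).
\end{equation}
Indeed, each disc of radius $R$ carries energy $O(\log T)$, and $R/\sigma\ge\Lambda^2$. So the remaining part of $\int\chi\,e(u(T_-))$ is $O(e^{-\Lambda^2}\log T)=o(1)$.

First let $S$ be a unit disc whose centre is at distance at least $\Lambda^3\sigma$ from all the $a_j$. On $S+B_{\Lambda^2\sigma}$ we have $|A|\le C/(\Lambda^3\sigma)$. By \eqref{star}, the right side of \eqref{prop} is $o(1)$. Since $u$ is bounded in $C^2$,
\begin{equation}\label{far}
\big|1-|u|^2\big|+|\nabla u|\to0\quad\text{uniformly for }t\in[T_-,T_+]\text{ and }\min_j|x-a_j|\ge\Lambda^3\sigma.
\end{equation}
In particular, $u(t)$ keeps degree one on each circle $\partial B(a_j,\Lambda^3\sigma)$. At time $T_+$, each disc $B(a_j,\Lambda^3\sigma)$ therefore contains exactly one of the $d$ vortices.

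Next let $S=\{r\le|x-a_j|\le2r\}$. By \eqref{prop} and \eqref{star}, the energy of $u(t)$ in this annulus is bounded, uniformly on $[T_-,T_+]$.

\subsection{Localised dissipation}

Fix $j$, and let $\chi=\beta((x-a_j)/r)$. By \eqref{diss} and the bound on the annulus,
\begin{equation}\label{locdiss}
\frac d{dt}\int\chi^2e(u)+\frac12\int\chi^2|\partial_tu|^2\le2\int|\nabla\chi|^2|\nabla u|^2\le\frac C{r^2}.
\end{equation}
The integral of the right side over $[T_-,T_+]$ is $O(\Lambda^{-8})$.

We compute the localised energy at $T_\pm$. Let $z$ be the vortex near $a_j$ at that time, so that $|z-a_j|\le r/\Lambda$. By Theorem \ref{th:cited}, the energy in $B(z,b)$ is $\pi\log b+\gamma+o_b(1)$, with an absolute constant $\gamma$. Outside $B(z,b)$, \eqref{star} allows us to replace $e(u)$ by $\frac12|A|^2$. The other vortices are at distance much larger than $r$, so we may further replace it by $\frac12|x-z|^{-2}$. Therefore
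\[ \int\chi^2e(u(T_\pm))=\pi\log r+\gamma_\beta+o(1), \]
with the \emph{same} constant $\gamma_\beta$ at both times. Integrating \eqref{locdiss} gives
\begin{equation}\label{quiet}
\int_{T_-}^{T_+}\!\!\int_{B(a_j,r)}|\partial_tu|^2\to0,\qquad\sup_{[T_-,T_+]}\int_{B(a_j,r)}e(u)\le\pi\log r+C.
\end{equation}

\subsection{Persistence of the core}

With $b_1$ from Lemma \ref{lem:circle}, fix $b_*\ge b_1$ such that $|U|\ge\frac78$ outside $B_{b_*-1}$. Say that $t\in[T_-,T]$ is \emph{$\kappa$-simple} if there is $y\in B(a_j,r/4)$ such that $|u(t)|\ge\kappa$ on $B(a_j,r)\setminus B(y,b_*)$.

Let $t$ be any sequence of $\frac12$-simple times. By \eqref{far}, the circles centred at $y$ with radii in $[b_*,r/2]$ carry degree one. Lemma \ref{lem:circle} gives
\begin{equation}\label{lower}
\int_{B(y,r/2)}e(u(t))\ge\pi\log r+c\int_{B(y,r/2)}V(u(t))-C.
\end{equation}
By \eqref{quiet}, $\int_{B(y,r/2)}V(u(t))$ is bounded.

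Now let $x=y$, or let $x$ be any sequence of points in $B(a_j,\Lambda^3\sigma)$. By \eqref{quiet}, every local limit of $u(t+\cdot,x+\cdot)$ on $[0,1]\times\R^2$ is independent of time. It is thus a stationary solution with finite potential energy. If $|x-y|\to\infty$, it has no zero, so it is a constant of modulus one. If $x=y$, it has degree one, so it is $e^{i\alpha}U(\cdot-a)$ for some $\alpha$ and $a$. In that case $u(t)$ vanishes near $y+a$, and \eqref{far} shows that $y+a\in B(a_j,r/4)$.

It follows that, for $T$ large, every $\frac12$-simple time is $\frac34$-simple. Since $\partial_tu$ is bounded, all times within a fixed distance of a $\frac34$-simple time are $\frac12$-simple. The time $T_-$ is $\frac12$-simple by Lemma \ref{lem:dec}. By induction, so is $T$.

The description of the local limits therefore applies at time $T$. The only zero of $U$ is nondegenerate, so $u(T)$ has exactly one zero $z_j(T)$ in $B(a_j,r)$, and this zero is nondegenerate. By \eqref{far} there are no further zeros, and $\mathbf d(u(T),U_{z(T)})\to0$. Smoothness in time follows from the implicit function theorem.

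Finally, the statement about the discs follows from \eqref{lower}, because $\log r\ge\frac12\log T-\sqrt{\log T}$ and
\[ r\le\sqrt T\,e^{-\frac14\sqrt{\log T}}\ll Re^{-C\Lambda^2}. \tag*{\qed} \]

\section{Proof of the decomposition}\label{sec:dec}

In this section we prove Lemma \ref{lem:dec}. Let $\eta=1-|u|^2$. Let $\mathbb Q=\nabla\Delta^{-1}\Div$ be the projection onto gradients, which is bounded on $L^q$ for $1<q<\infty$. We fix $\eps_1\in(0,\frac14]$ such that $\eps_1\|\mathbb Q\|_{L^4\to L^4}\le\frac12$.

\subsection{Construction of the centres}

Call $x$ \emph{bad} if $|\eta(x)|\ge\eps_1$. Bad points lie in $B_R$, and satisfy $\int_{B(x,1)}V(u)\ge c$. The trace of $\mathbb S(u)$ is $-2V(u)$. So for $x\in B_R$ and $s\le R^{1/4}$, Pohozaev's identity gives
\[ 2\int_{B(x,s)}V(u)\le s\int_{\partial B(x,s)}e(u)+Cs\delta\sqrt{\log R}. \]
The last term is $o(1)$. Averaging in $ds/s$ over $[s_0,s_0^2]$, for $2\le s_0\le R^{1/8}$, we get
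\begin{equation}\label{poh}
2\int_{B(x,s_0)}V(u)\le\frac1{\log s_0}\int_{B(x,s_0^2)}e(u)+o(1).
\end{equation}
With $s_0=R^{1/32}$, this shows that $B(x,R^{1/16})$ carries energy at least $c\log R$ when $x$ is bad. So the bad set is covered by boundedly many discs of radius $2R^{1/16}$. With $s_0=R^{1/8}$, \eqref{poh} bounds the potential energy in a unit neighbourhood of each of these discs. Hence the bad set is covered by boundedly many unit discs.

After extraction, we find bad points $z_1,\dots,z_J$ whose mutual distances tend to infinity, and a fixed $b_0\ge1$, such that the bad set lies in $\bigcup_jB(z_j,b_0)$. We may also assume that $u(z_j+\cdot)\to Q_j$ in $C^2_{loc}$, where $f(Q_j)=0$, and that the degree $d_j$ of $u$ on $\partial B(z_j,b_0)$ does not depend on $n$. Clearly $\sum d_j=d$.

\subsection{Estimates on the phase and the modulus}

On $\Omega(b_0)$, write locally $u=\rho e^{i\phi}$. The field $\nabla\phi-A$ has no circulation, so it equals $\nabla\psi$ for a single valued $\psi$. Extend $\psi$ to the discs with a bounded gradient. By \eqref{conf},
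\[ P=\|\nabla\psi\|\le C\sqrt{\log R},\qquad\|\nabla\psi\|_{L^2(|x|>2R)}\le C; \]
for the second bound we use $|A-d\nabla\theta|\le CR|x|^{-2}$ when $|x|>2R$. Define
\[ k=u\wedge\nabla u-A-\nabla\psi,\qquad p=\nabla\psi+\mathbb Qk. \]
The field $k$ is bounded, and equals $-\eta\nabla\phi$ on $\Omega(b_0)$. In particular $\|k\|+\|p\|\le C\sqrt{\log R}$. Moreover $\curl p=0$ and $\Div p=u\wedge f(u)$, so $\|\nabla p\|\le C\delta$. The Gagliardo-Nirenberg inequality gives
\begin{equation}\label{pL4}
\|p\|_{L^3}+\|p\|_{L^4}\to0,\qquad\|p\|_{L^4}^2\le C\|p\|\,\delta.
\end{equation}
The norm $\|\nabla\psi\|_{L^4}$ is finite, and
\[ \|\nabla\psi\|_{L^4}\le\|p\|_{L^4}+\|\mathbb Qk\|_{L^4}\le C+\tfrac12\big(\|A\|_{L^4}+\|\nabla\psi\|_{L^4}\big). \]
Since $A$ is bounded in $L^3\cap L^4$, we conclude that $\|\nabla\phi\|_{L^4(\Omega(b_0))}\le C$.

On $\Omega(b_0)$, the modulus solves $\Delta\rho+\eta\rho=\rho|\nabla\phi|^2+f(u)\cdot e^{i\phi}$. For $b\ge b_0$, multiply this equation by $(1-\rho)\prod_j\big(1-\beta((x-z_j)/b)\big)^2$ and integrate. We obtain
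\begin{equation}\label{modulus}
\int_{\Omega(2b)}|\nabla\rho|^2+V(u)\le C\|\nabla\phi\|^4_{L^4(\Omega(b))}+C\delta^2+\frac C{b^2}\int_{\Omega(b)\setminus\Omega(2b)}V(u).
\end{equation}
With $b=b_0$, this gives $\int V(u)+\int_{\Omega(b_0)}|\nabla\rho|^2\le C$. By H\"older's inequality, $k$ is bounded in $L^{4/3}\cap L^4$, and so is $\mathbb Qk$. Consequently
\begin{equation}\label{phase}
\nabla\phi=A+p-\mathbb Qk\ \text{ is bounded in }L^3(\Omega(b_0)),\qquad\big|\,\|p\|-P\,\big|\le C.
\end{equation}
Also $\|p\|_{L^2(|x|>2R)}\le C$. Poincar\'e's inequality on $B_{4R}$ then gives $\|p\|\le C+CR\delta$. This proves the bound on $P$.

\subsection{The profiles and the remainder}

Each $Q_j$ has finite potential energy, and $|Q_j(0)|\ne1$. By Theorem \ref{th:cited}, it is a vortex, and its degree $d_j$ is not zero.

Around any sequence of points whose distance to the $z_j$ tends to infinity, local limits of $u$ are stationary, have finite potential energy, and do not vanish. They are therefore constants of modulus one. Hence
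\[ \sup_{\Omega(b)}\big(|\eta|+|\nabla u|\big)=o_b(1), \]
and point 1 of the lemma follows.

On $\Omega(b_0)$ we have
\begin{equation}\label{tensor}
\nabla u\otimes\nabla u=\nabla\rho\otimes\nabla\rho+(1-\eta)\nabla\phi\otimes\nabla\phi,
\end{equation}
and $\int_{\Omega(b_0)}|\eta||\nabla\phi|^2\le C$. This proves the first estimate in \eqref{coer}. For the second, we use that
\[ \frac12\int_{B_s}|A|^2=\pi d^2\log s+W(z)+O(1)\qquad\text{for $s$ large}. \]
The cross term $\int_{B_s}A\cdot\nabla\psi$ tends to $0$ along a sequence $s\to\infty$. Indeed $\Div A=0$, the normal component of $A$ on $\partial B_s$ has mean zero and is $O(s^{-2})$ for fixed $n$, and $\nabla\psi\in L^2$.

It remains to prove \eqref{star}. Interpolating between the $L^3$ bound in \eqref{phase} and the $L^\infty$ bound above gives $\|\nabla\phi\|_{L^4(\Omega(b))}=o_b(1)$. Then \eqref{modulus} yields
\[ \int_{\Omega(b)}|\nabla\rho|^2+V(u)+|\eta||\nabla\phi|^2=o_b(1). \]
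Since $\|A\|_{L^4(\Omega(b))}\le Cb^{-1/2}$, \eqref{pL4} and \eqref{phase} give $\|\mathbb Qk\|_{L^4(\Omega(b))}=o_b(1)$. With the $L^{4/3}$ bound on $\mathbb Qk$, H\"older's inequality gives
\[ \int_{\Omega(b)}\big(|A|+|\mathbb Qk|\big)|\mathbb Qk|=o_b(1). \]
Finally, on a disc $D$ of radius $r$ we have $\|A\|_{L^{4/3}(D)}\le Cr^{1/2}$. Hence
\[ \int_D\big(|A|+|p|\big)|p|\le Cr^{1/2}\|p\|_{L^4}+Cr\|p\|_{L^4}^2\to0, \]
because $r\|p\|_{L^4}^2\le Cr(1+P)\delta$ by \eqref{pL4} and \eqref{phase}. Inserting these three estimates in \eqref{tensor}, with $\nabla\phi=A+p-\mathbb Qk$, gives \eqref{star}.\qed

\section*{Index of notations}

\noindent\begin{tabular}{@{}ll@{}}
$U$, $U_z$, $W$, $\mathbf d$ & simple vortex, multi-vortex, interaction, distance (Section 1.1)\\
$X_d$, $\T_L$, $\xi$, $\E$, $\F$ & data space, tail, excess on circles, energy, force (Section 1.2)\\
$m$, $\ell$, $\mathcal G$, $\mathcal H$, $\mathcal C_d$ & quantities in the main results (Section 1.3)\\
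$\Lambda$, $R(T)$, $\beta$, $\eps_1$ & scales, cut-off, threshold for the cores (Section 2.1)\\
$A$, $\Omega(b)$, $\delta$, $P$, $\mu$, $\lambda$, $K_Y$ & quantities in the decomposition (Section 2.1)
\end{tabular}

\end{document}
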